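\documentclass[11pt,twoside,reqno]{amsart}

\usepackage{amssymb}
\usepackage[final]{hyperref}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\ti{\tilde}
\def\d{\delta}
\def\l{\lambda}
\def\g{\gamma}
\def\G{\Gamma}
\def\s{\sigma}
\def\f{\varphi}
\def\nlhat{\overset{\ \curlywedge}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We give a short, self-contained proof that the non-linear Fourier transform $b/a$ of a square summable potential on the half-line converges almost everywhere. The proof also gives a weak-type estimate for the maximal operator. It is based on the rate at which the Riccati flow of a Dirac system contracts the hyperbolic metric.
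\end{abstract}

\title[A short proof of pointwise convergence]{A short proof of pointwise convergence of the non-linear Fourier transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

A Dirac system on the half-line with potential $f$, cut off at time $T$, has two scattering coefficients $a(T,s)$ and $b(T,s)$. To first order in $f$, the ratio $b/a$ is a partial Fourier integral of $f$, and for this reason it is called a non-linear Fourier transform, see \cite{TT}. For $f\in L^2$, partial Fourier integrals converge almost everywhere by the theorem of Carleson \cite{C}, later reproved by Fefferman \cite{F} and by Lacey and Thiele \cite{LT}. It is natural to ask for the same property of $b/a$.

For $f\in L^p$, $1\le p<2$, convergence follows from the work of Christ and Kiselev \cite{CK}. Muscalu, Tao and Thiele showed that the multilinear method behind that result breaks down at $p=2$ \cite{MTT1}, and they settled a Cantor group model of the $L^2$ problem \cite{MTT}. Denisov \cite{Den1,Den2} recently proved that the coefficients $a$ and $b$ themselves need not converge almost everywhere when $f\in L^2$.

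Convergence of the ratio for all real $f\in L^2(\R_+)$ is the main theorem of Poltoratski's paper \cite{P}. The argument there uses de Branges spaces, universality of reproducing kernels and the motion of resonances. According to \cite[Section 1.5]{BN}, Mnatsakanyan found an error in the published version, and a revised argument was posted on the arXiv. The later preprint \cite{P2} describes the problem as open and proves convergence of $|a|$ when the integrals of $|f|$ over the intervals $(2^n,2^{n+1})$ are bounded.

In this paper we prove the theorem stated in \cite{P}, for real or complex potentials, see Theorem \ref{main} in Section \ref{secNLFT}. We obtain it from a maximal estimate, Theorem \ref{max}. No result of the papers above is used, and neither is Carleson's theorem or any spectral theory. The tools are the Schwarz--Pick lemma, the Poisson inequality for positive superharmonic functions, Cauchy's theorem and the Vitali covering lemma.

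\medskip

Here is an outline of the argument. For $z$ in the upper half-plane the system generates a flow of M\"obius maps of the unit disk into itself. The part of the potential before time $t$ determines a point $\theta_-(t,z)$ of the disk, holomorphic in $z$, whose modulus on the real line is $|b/a|$. The part after time $t$ determines a point $\theta_+(t,z)$, anti-holomorphic in $z$. The distance $A(t,z)$ between the two points serves as a local Fourier coefficient.

We first show that $A$ is rarely large. The flow over a time interval contracts the hyperbolic metric at least as strongly as the free flow does, and the excess is a non-negative superharmonic function of $z$. Cutting the interval at a time where $A>\d$ lowers the excess by a multiple of $\d^2$. Hence the number of essentially different places where $A>\d$ is, on average, at most a power of $1/\d$.

Where $A\le\d$, a holomorphic function is close to an anti-holomorphic one. Cauchy's theorem then shows that, for a fixed $t$, the function $\theta_-$ is almost constant there, apart from a set so small that it compensates for any power of $1/\d$. To finish, we follow $\theta_-(t,x+iy)$ from $y=\infty$ down to $y=0$ and add up the contributions of the dyadic values of $\d$.

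This scheme is adapted from the original proof of Carleson \cite{C}. From it we take the sorting of local Fourier coefficients by size, the selection of frequencies by decrease of energy, the replacement of a frequency by a nearby selected one, and the use of exponentially small exceptional sets. Tiles come from \cite{F,LT} and, in the non-linear setting, from \cite{MTT}. In the linear theory, Di Plinio \cite{DP} also derives Carleson's theorem from a packing property of separated tiles and pointwise estimates off exceptional sets. Our superharmonic function is modeled on the entropy function of Bessonov and Denisov \cite{BD}, of which it is a version for a finite time interval. Lemma \ref{lemTree} is the classical argument for exponential integrability of conjugate functions, carried out on a sawtooth contour. The ingredients that we have not seen elsewhere are the cutting inequality of Lemma \ref{lemCut} and its use along a random walk in Lemma \ref{lemPack}.

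\medskip

The paper is divided as follows:

\begin{itemize}
\item Section \ref{secNLFT} defines the transform and states the results.
\item Section \ref{secRic} describes the Riccati flow and the functions $\theta_\pm$ and $A$.
\item Section \ref{secEnt} introduces the entropy of a time interval.
\item Section \ref{secPack} counts the places where $A$ is large.
\item Section \ref{secCone} estimates $\theta_-$ in the regions where $A$ is small.
\item Section \ref{secPMT} proves Theorems \ref{main} and \ref{max}.
\item The appendix extends the convergence to complex points near the real line.
\end{itemize}

\section{Dirac systems and NLFT}\label{secNLFT}

We follow the normalization of \cite{P}. For a real $f\in L^2(\R_+)$ consider the system
\begin{equation}\label{eqDS}
\begin{pmatrix}0&1\\-1&0\end{pmatrix}\dot X=zX-\begin{pmatrix}0&f\\ f&0\end{pmatrix}X,\qquad X=\begin{pmatrix}X_1\\X_2\end{pmatrix}.
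\end{equation}
Let $E$ and $\ti E$ be the functions $X_1-iX_2$ for the solutions with $X(0)=(1,0)^T$ and $X(0)=(0,1)^T$. The scattering coefficients are
$$a(t,z)=\tfrac12e^{itz}(E+i\ti E),\qquad b(t,z)=\tfrac12e^{itz}(E-i\ti E).$$
With the notation $F^\#(z)=\overline{F(\bar z)}$, the system \eqref{eqDS} is equivalent to
\begin{equation}\label{eqPhi}
\dot\Phi=\begin{pmatrix}iz&\bar f\\ f&-iz\end{pmatrix}\Phi,\quad \Phi(0,z)=I,\qquad
\Phi=\begin{pmatrix}e^{itz}a^\#&e^{itz}b^\#\\ e^{-itz}b&e^{-itz}a\end{pmatrix}.
\end{equation}
From now on $f$ may be complex, and \eqref{eqPhi} is the definition of $a$ and $b$. These functions are entire in $z$. Since $\det\Phi=1$, we have $|a|^2-|b|^2=1$ for real $z$.

The non-linear Fourier transform of the restriction $f_T$ of $f$ to $(0,T)$ is
$$\nlhat f_T(z)=\frac{b(T,z)}{a(T,z)}.$$
The transform $\nlhat f$ of the whole potential is the limit of $\nlhat f_T$ as $T\to\infty$. It can be understood either as the limit in measure on bounded subsets of $\R$ or as the boundary function of the limit in the upper half-plane $\C_+$. Our proof will show that both exist and agree.

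\begin{theorem}\label{main}
Let $f\in L^2(\R_+)$. Then for almost every $s\in\R$,
$$\lim_{T\to\infty}\nlhat f_T(s)=\nlhat f(s)\qquad\text{and}\qquad |\nlhat f(s)|<1 .$$
\end{theorem}

\begin{theorem}\label{max}
There is an absolute constant $C$ such that for all $f\in L^2(\R_+)$ and $0<\l<1$,
$$\Big|\Big\{s\in\R:\ \sup_{T>0}|\nlhat f_T(s)|>\l\Big\}\Big|\le C\l^{-4}\|f\|_2^2 .$$
\end{theorem}

We make no attempt to optimize the power of $\l$. Since $|a|^{-2}=1-|\nlhat f_T|^2$ on $\R$, Theorem \ref{main} implies that $|a|$, $|b|$, $|E|=|a+b|$ and $|\ti E|=|a-b|$ have finite limits for almost every $s$. For such $z=s$ all solutions of \eqref{eqDS} are bounded. The uniform convergence for $|z-s|\le K/T$, also stated in \cite{P}, is deduced from Theorem \ref{main} in the appendix.

Below, $C$ denotes absolute constants that may change from line to line. We write $z=x+iy$, $z_j=x_j+iy_j$, and we extend $f$ by zero to $t<0$.

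\section{The Riccati flow}\label{secRic}

In the unit disk $\D$ we use the pseudo-hyperbolic and the hyperbolic metrics
$$\rho(w,w')=\left|\frac{w-w'}{1-\bar w'w}\right|,\qquad d=\log\frac{1+\rho}{1-\rho},$$
see \cite[Chapter I]{G}. Both are complete and invariant under automorphisms of $\D$. The length element of $d$ is $2|dw|/(1-|w|^2)$. We have $|w-w'|\le2\rho$ and $|w-w'|\le d/2$, and also $d\le3\rho$ when $\rho\le1/2$.

The ratio $\theta$ of the first to the second component of a vector solution of \eqref{eqPhi} satisfies the Riccati equation
\begin{equation}\label{eqRic}
\dot\theta=2iz\theta+\bar f-f\theta^2 .
\end{equation}
Let $\f^z_{u,v}$ be the map $\theta(u)\mapsto\theta(v)$. It is the M\"obius transformation of the Riemann sphere with the matrix $\Phi(v,z)\Phi(u,z)^{-1}$. In particular,
\begin{equation}\label{eqMob}
\f^z_{0,t}(w)=e^{2itz}\,\frac{a^\#w+b^\#}{bw+a}.
\end{equation}
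By \eqref{eqRic},
\begin{equation}\label{eqMod}
\frac{d}{dt}(1-|\theta|^2)=4y|\theta|^2-2(1-|\theta|^2)\Re(f\theta).
\end{equation}
Read as a linear equation for $q=1-|\theta|^2$, this is $\dot q=4y-(4y+2\Re(f\theta))q$. Hence $\f^z_{u,v}$ is an automorphism of $\D$ for real $z$, and it maps $\overline\D$ into $\D$ if $y>0$ and $u<v$. In particular, the denominator in \eqref{eqMob} has no zeros $w\in\overline\D$, so that $|\nlhat f_t|<1$ in the closed upper half-plane.

Equation \eqref{eqMod} also gives $\frac d{dt}|\theta|\le-2y|\theta|+|f|(1-|\theta|^2)$ for solutions in $\D$. Therefore, if $y\ge0$ and $\theta(u)=0$, then for $t\ge u$
\begin{equation}\label{eqApriori}
|\theta(t)|\le\int_u^te^{-2y(t-\tau)}|f(\tau)|\,d\tau,\qquad d(0,\theta(t))\le2\int_u^t|f(\tau)|\,d\tau .
\end{equation}

{\it From here to the end of Section \ref{secCone} we assume that $f$ has compact support.} No constant will depend on the support.

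Let $\theta_-(t,z)$ be the solution of \eqref{eqRic} that vanishes for $t\le0$. For each $t$ it is a holomorphic map of $\C_+$ into $\D$, continuous up to $\R$. By \eqref{eqMob},
\begin{equation}\label{eqBdry}
|\theta_-(t,x)|=|\nlhat f_t(x)|,\qquad x\in\R,\ t>0.
\end{equation}
For $z\in\C_+$ let $\psi(t,z)$ be the solution of \eqref{eqRic} on the sphere that equals $\infty$ for large $t$. It never belongs to $\overline\D$, since otherwise it would stay there. Hence
$$\theta_+(t,z)=1/\overline{\psi(t,z)}$$
is, for each $t$, an anti-holomorphic map of $\C_+$ into $\D$. We put
$$A(t,z)=\rho\big(\theta_-(t,z),\theta_+(t,z)\big),\qquad t\in\R,\ z\in\C_+.$$

\begin{remark}\rm
To first order in $f$, the difference $\theta_--\theta_+$ equals
$$\int e^{2ix(t-\tau)}e^{-2y|t-\tau|}\,\overline{f(\tau)}\,d\tau.$$
Thus $A(t,z)$ is an analog of a Fourier coefficient of $f$ computed in a window of length $1/y$ around $t$.
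\end{remark}

\section{The entropy of an interval}\label{secEnt}

Let $\f$ be a M\"obius transformation that maps $\overline\D$ into $\D$. Its hyperbolic derivative and its contraction ratio are
$$D\f(w)=\frac{|\f'(w)|(1-|w|^2)}{1-|\f(w)|^2},\qquad r(\f)=\sup_{w\in\D}D\f(w).$$
A suitable automorphism of $\D$ moves the disk $\f(\D)$ to a disk centered at $0$. Hence $\f(w)=\s_1(r\s_2(w))$ for some automorphisms $\s_1,\s_2$ and some $0<r<1$. Then
\begin{equation}\label{eqNormal}
D\f(w)=r\,\frac{1-|\s_2(w)|^2}{1-r^2|\s_2(w)|^2}\le r\Big(1-(1-r^2)|\s_2(w)|^2\Big).
\end{equation}
It follows that $r=r(\f)$. Note also that the $\rho$-diameter of $\f(\D)$ is at most $2r$.

For $u<v$ and $z\in\C_+$ we define the {\it entropy} of the interval $(u,v)$ by
$$e_{u,v}(z)=-\log r(\f^z_{u,v})-2y(v-u).$$
It vanishes when $f=0$. Let $P_h(x)=\frac1\pi\frac h{x^2+h^2}$ be the Poisson kernel.

\begin{lemma}\label{lemEnt}
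The function $e=e_{u,v}$ is non-negative, and for $0<y<Y$,
\begin{equation}\label{eqSuper}
\int_\R P_{Y-y}(x-x')\,e(x'+iy)\,dx'\le e(x+iY),
\end{equation}
\begin{equation}\label{eqTotal}
\int_\R e(x+iy)\,dx\le\pi\|f\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $w\in\D$ and let $\theta(t)=\f^z_{u,t}(w)$. Differentiating \eqref{eqRic} with respect to $w$ we get
$$\frac d{dt}\log|(\f^z_{u,t})'(w)|=-2y-2\Re(f\theta).$$
Together with \eqref{eqMod} this gives
\begin{equation}\label{eqHw}
H_w(z):=-\log D\f^z_{u,v}(w)-2y(v-u)=4y\int_u^v\frac{|\theta(t)|^2}{1-|\theta(t)|^2}\,dt .
\end{equation}
Hence $e=\inf_wH_w$ is non-negative and upper semicontinuous.

The functions $\f^z_{u,v}(w)$ and $(\f^z_{u,v})'(w)$ are holomorphic in $z\in\C_+$, and the second has no zeros. So $H_w(z)$ is the sum of a harmonic function and the superharmonic function $\log(1-|\f^z_{u,v}(w)|^2)$. A non-negative continuous superharmonic function in a half-plane majorizes the Poisson integral of its boundary values. Applying this in $\{\Im z\ge y\}$ and using $e\le H_w$, we see that the left side of \eqref{eqSuper} is at most $H_w(x+iY)$. The infimum over $w$ gives \eqref{eqSuper}.

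Now take $w=0$ and $z=iY$. By \eqref{eqApriori} and the inequalities of Young and Cauchy--Schwarz,
$$\int_u^v|\theta|^2\,dt\le\frac{\|f\|_2^2}{4Y^2},\qquad\sup_{u\le t\le v}|\theta(t)|^2\le\frac{\|f\|_2^2}{4Y}.$$
By \eqref{eqHw}, $\limsup_{Y\to\infty}Ye(iY)\le\|f\|_2^2$. Multiply \eqref{eqSuper}, with $x=0$, by $\pi Y$ and let $Y\to\infty$. Since $\pi YP_{Y-y}\to1$ pointwise, Fatou's lemma gives \eqref{eqTotal}.
\end{proof}

By the chain rule, $e_{u,v}\ge e_{u,t}+e_{t,v}$ for $u<t<v$. The next lemma shows that a definite amount of entropy is lost in this inequality when $A(t,z)$ is not small.

\begin{lemma}\label{lemCut}
Let $0<\d\le1/16$, $u<t<v$ and $z\in\C_+$. Suppose that $A(t,z)\ge\d/2$ and that both $t-u$ and $v-t$ are at least $y^{-1}\log(1/\d)$. Then
$$e_{u,t}(z)+e_{t,v}(z)\le e_{u,v}(z)-\d^2/32 .$$
\end{lemma}

\begin{proof}
We omit $z$ from the notation. Let $r_1=r(\f_{u,t})$ and $r_2=r(\f_{t,v})$. Since the entropy is non-negative, $r_1,r_2\le\d^2\le\d/16$.

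Write $\f_{t,v}(w)=\s_1(r_2\s_2(w))$ and put $c=\s_2^{-1}(0)$. The point $\f_{t,v}(\psi(t))=\psi(v)$ lies outside $\overline\D$, so $|\s_2(\psi(t))|>1/r_2$. Automorphisms of $\D$ commute with the reflection in the unit circle. Therefore
$$\rho(\theta_+(t),c)=|\s_2(\theta_+(t))|<r_2 .$$
The disk $\f_{u,t}(\D)$ contains $\theta_-(t)$ and has $\rho$-diameter at most $2r_1$. By the triangle inequality, every point $w$ of this disk satisfies
$$|\s_2(w)|=\rho(w,c)\ge A(t,z)-2r_1-r_2\ge\d/4 .$$
By \eqref{eqNormal}, $D\f_{t,v}(w)\le r_2(1-\d^2/32)$ for such $w$. The chain rule now gives $r(\f_{u,v})\le r_1r_2e^{-\d^2/32}$, and it remains to take logarithms.
\end{proof}

\section{Packing of tiles}\label{secPack}

In this section $0<\d\le1/16$ and $L=\log(1/\d)$. The {\it tile} of a pair $(t,z)\in\R\times\C_+$ is the rectangle
$$I\times\omega=[x-y,\,x+y]\times[t-L/y,\,t+L/y].$$

\begin{lemma}\label{lemPack}
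Suppose that the pairs $(t_j,z_j)$, $1\le j\le n$, have disjoint tiles $I_j\times\omega_j$ and that $A(t_j,z_j)>\d$ for all $j$. Then
$$\sum_j y_j\le128\pi\,\d^{-3}\|f\|_2^2 .$$
\end{lemma}

\begin{proof}
Order the pairs so that $y_1\ge\dots\ge y_n$ and put $y_{n+1}=0$. We use a random walk that descends through these heights. Let $m$ be the measure on the sequences $(X_1,\dots,X_{n+1})\in\R^{n+1}$ given by
$$dm=dX_1\prod_{j=1}^nP_{y_j-y_{j+1}}(X_{j+1}-X_j)\,dX_{j+1},$$
where $P_0$ stands for the unit mass at $0$. The distribution of each $X_j$ is Lebesgue measure. Since $P_h*P_{h'}=P_{h+h'}$, the conditional density of $X_{n+1}-X_j$ given $X_j$ is $P_{y_j}$.

Put $Z_j=X_j+iy_j$ and say that $j$ is {\it hit} if $|X_j-x_j|\le\d y_j/2$. In that case the Schwarz--Pick lemma gives
$$\rho\big(\theta_\pm(t_j,Z_j),\theta_\pm(t_j,z_j)\big)\le\frac{|Z_j-z_j|}{|Z_j-\bar z_j|}\le\frac\d4,$$
and so $A(t_j,Z_j)\ge\d/2$.

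For a finite set $\Xi\subset\R$ let $e_\Xi$ be the sum of $e_{u,v}$ over all pairs of consecutive points $u<v$ of $\Xi$. Let $\Xi_0=\{-R,R\}$, where $(-R,R)$ contains all the intervals $\omega_j$. Define
$$\Xi_j=\begin{cases}\Xi_{j-1}\cup\{t_j\}&\text{if $j$ is hit and }\Xi_{j-1}\cap\omega_j=\emptyset,\\ \Xi_{j-1}&\text{otherwise.}\end{cases}$$
By Lemma \ref{lemCut},
$$e_{\Xi_j}(Z_j)\le e_{\Xi_{j-1}}(Z_j)-\frac{\d^2}{32}\,(\#\Xi_j-\#\Xi_{j-1}).$$
The set $\Xi_j$ depends only on $X_1,\dots,X_j$. Hence, integrating first in $X_{j+1}$ and using \eqref{eqSuper}, we get
$$\int e_{\Xi_j}(Z_{j+1})\,dm\le\int e_{\Xi_j}(Z_j)\,dm,\qquad j<n.$$
Let $N=\#\Xi_n-2$ be the number of added points. The last two inequalities and \eqref{eqTotal} yield
\begin{equation}\label{eqN}
\frac{\d^2}{32}\int N\,dm\le\int e_{\Xi_0}(Z_1)\,dm\le\pi\|f\|_2^2 .
\end{equation}

If $j$ is hit, then $\omega_j$ contains an added point, either $t_j$ or an earlier one. Since the tiles are disjoint, the intervals $\omega_j$ for which $X_{n+1}\in I_j$ are disjoint. Therefore
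$$N\ge\#\{j:\ j\text{ is hit and }X_{n+1}\in I_j\}.$$
The event that $j$ is hit has measure $\d y_j$. If in addition $|X_{n+1}-X_j|\le y_j/2$, which has conditional probability $\frac2\pi\arctan\frac12>\frac14$, then $X_{n+1}\in I_j$. Thus $\int N\,dm\ge\frac\d4\sum y_j$, and the statement follows from \eqref{eqN}.
\end{proof}

With $z\in\C_+$ we associate a cone and a wider truncated cone,
$$V(z)=\{z':\ \Im z'\ge y+|\Re z'-x|\},$$
$$\G(z)=\{z':\ \Im z'\ge y/2,\ |\Re z'-x|\le3\Im z'\}.$$
For every $z'\in V(z)$ the closed disk with center $z'$ and radius $\frac12\Im z'$ lies in $\G(z)$. Put
$$A^*(t,z)=\sup\{A(t',z'):\ z'\in\G(z),\ |t'-t|\le1/y\}.$$
Note that $A^*(t,x+iy)$ is a non-increasing function of $y$.

\begin{corollary}\label{corCover}
There is an at most countable family $\mathcal F(\d)$ of pairs $(\xi,\zeta)\in\R\times\C_+$ such that
$$\sum_{(\xi,\zeta)\in\mathcal F(\d)}\Im\zeta\le C\d^{-3}\|f\|_2^2$$
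and, whenever $A^*(t,z)>\d$, some $(\xi,\zeta)\in\mathcal F(\d)$ satisfies
\begin{equation}\label{eqNear}
\zeta\in V(z),\qquad\Im\zeta\ge2y,\qquad|t-\xi|\le7L/y .
\end{equation}
\end{corollary}

\begin{proof}
Consider all pairs $(t',z')$ with $A(t',z')>\d$. By Lemma \ref{lemPack} with $n=1$, their heights $y'=\Im z'$ are bounded by some $Y$. For $k=0,1,\dots$ in turn, select a maximal family of such pairs with heights in $(2^{-k-1}Y,2^{-k}Y]$ whose tiles are disjoint from one another and from those selected earlier. By Lemma \ref{lemPack} each of these families is finite, and all the selected pairs $(t_j,z_j)$ together satisfy $\sum y_j\le C\d^{-3}\|f\|_2^2$. Let $\mathcal F(\d)$ consist of the pairs $(t_j,\,x_j+13iy_j)$.

If $A^*(t,z)>\d$, choose $z'=x'+iy'\in\G(z)$ and $|t'-t|\le1/y$ with $A(t',z')>\d$. By maximality, the tile of $(t',z')$ meets a selected tile with $y_j>y'/2$. Then
$$y\le2y'\le4y_j,\qquad|x-x_j|\le3y'+(y'+y_j)\le9y_j,$$
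$$|t-t_j|\le\frac1y+\frac L{y'}+\frac L{y_j}\le\frac{7L}y .$$
These inequalities imply \eqref{eqNear}.
\end{proof}

\section{Estimates in cones}\label{secCone}

In the first two lemmas $t$ is fixed and omitted from the notation. They use only the fact that $\theta_-$ is holomorphic and $\theta_+$ is anti-holomorphic. Composing both functions with the same automorphism of $\D$ preserves this fact and does not change $A$. We always have $|\theta_--\theta_+|\le2A$.

\begin{lemma}\label{lemBloch}
If $A\le\d$ on $\G(z)$, then
$$\frac{2|\theta_-'(z')|}{1-|\theta_-(z')|^2}\le\frac{8\d}{\Im z'}\qquad\text{for all }z'\in V(z).$$
\end{lemma}

\begin{proof}
Applying an automorphism, we may assume that $\theta_-(z')=0$. Let $R=\frac12\Im z'$. Since $\theta_+$ is anti-holomorphic,
$$\theta_-'(z')=\frac1{2\pi R}\int_0^{2\pi}(\theta_--\theta_+)(z'+Re^{i\tau})\,e^{-i\tau}\,d\tau .$$
The circle of integration lies in $\G(z)$. Hence $|\theta_-'(z')|\le2\d/R$.
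\end{proof}

The bound of Lemma \ref{lemBloch} allows $\theta_-$ to drift by a multiple of $\d$ on every dyadic scale. The next lemma shows that over most points of the real line these drifts do not accumulate.

\begin{lemma}\label{lemTree}
Let $\zeta\in\C_+$ and $\d,\eta>0$. Call a point $z\in\C_+$ {\rm bad} if
$$\zeta\in V(z),\quad\Im\zeta\ge2y,\quad A\le\d\text{ on }\G(z),\quad\rho(\theta_-(z),\theta_-(\zeta))>\eta .$$
Then the real parts of the bad points form a set of outer measure at most $Ce^{-\eta/(4\d)}\Im\zeta$.
\end{lemma}

\begin{proof}
Let $Y=\Im\zeta$. We may assume that $\theta_-(\zeta)=0$. Then each bad point satisfies $\Re(\kappa\theta_-(z))>\eta/2$ for one of the four numbers $\kappa=\pm1,\pm i$. After a rotation of $\D$, it is enough to treat the bad points with $\Re\theta_-(z)>\eta/2$. By the Vitali covering lemma, it then suffices to prove that
\begin{equation}\label{eqSum}
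\sum_k y_k\le Ce^{-\eta/(4\d)}Y
\end{equation}
for every finite family of such points $z_k$ for which the intervals $[x_k-3y_k,\,x_k+3y_k]$ are disjoint.

Put
$$\g(x)=\min_k\,(y_k+|x-x_k|),\qquad J=\{x:\ \g(x)\le Y\}.$$
The set $J$ is a union of intervals of length at most $2Y$, each of which contains $\Re\zeta$. So $J$ is an interval, $|J|\le4Y$, and $\g=Y$ at its endpoints. The function
$$h=\exp\frac{\theta_-+\overline{\theta_+}}{4\d}$$
is holomorphic in $\C_+$. By Cauchy's theorem,
\begin{equation}\label{eqCauchy}
\int_Jh(x+i\g(x))\,(1+i\g'(x))\,dx=\int_Jh(x+iY)\,dx .
\end{equation}
Both contours lie in $\bigcup V(z_k)$. There $|\theta_--\theta_+|\le2\d$, and so
\begin{equation}\label{eqh}
h=\exp\Big(\frac{\Re\theta_-}{2\d}+\varepsilon\Big),\qquad\text{where }\ \varepsilon=\frac{\overline{\theta_+-\theta_-}}{4\d},\quad|\varepsilon|\le\frac12 .
\end{equation}

A point $x+iY$ with $x\in J$ is joined to $\zeta$ by a horizontal segment of length at most $2Y$ inside one of the cones $V(z_k)$. By Lemma \ref{lemBloch}, $|\theta_-(x+iY)|\le8\d$. Hence the right side of \eqref{eqCauchy} is at most $CY$ in absolute value.

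On the left side, $|\arg h|\le1/2$ and $|\g'|\le1$. So the real part of the integrand is at least
$$(\cos\tfrac12-\sin\tfrac12)|h|\ge|h|/3$$
almost everywhere on $J$. Suppose that $|x-x_k|\le y_k$. For $l\ne k$ we have $|x-x_l|\ge2y_k$. Therefore $\g(x)=y_k+|x-x_k|\le2y_k\le Y$, and $x\in J$. The point $x+i\g(x)$ is joined to $z_k$ by a segment of length at most $\sqrt2\,y_k$ inside $V(z_k)$. By Lemma \ref{lemBloch}, $\Re\theta_-\ge\eta/2-6\d$ at this point, and by \eqref{eqh}, $|h|\ge e^{\eta/(4\d)-4}$ there. Thus the real part of the left side of \eqref{eqCauchy} is at least $\frac23e^{\eta/(4\d)-4}\sum y_k$. This proves \eqref{eqSum}.
\end{proof}

It remains to compare nearby times. For $x\in\R$ put
$$M(x)=\sup\{d(0,\theta_-(t,x+iy)):\ t\in\R,\ y\ge0\}.$$
This is the quantity that we want to estimate. By \eqref{eqApriori} it is finite, $M(x)\le2\|f\|_1$.

\begin{lemma}\label{lemTime}
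Let $0<y_1\le y_2$. Then the function
$$t\mapsto d\big(\theta_-(t,x+iy_1),\,\theta_-(t,x+iy_2)\big)$$
is Lipschitz with constant $2y_2e^{M(x)}$.
\end{lemma}

\begin{proof}
For $k=1,2$ write $\theta_k(t)=\theta_-(t,x+iy_k)=\f^x_{0,t}(w_k(t))$. The maps $\f^x_{0,t}$ are hyperbolic isometries, so the function in question equals $d(w_1(t),w_2(t))$. Comparing the equations \eqref{eqRic} for $z=x+iy_k$ and $z=x$, we find that
$$(\f^x_{0,t})'(w_k)\,\dot w_k=-2y_k\theta_k .$$
Hence the hyperbolic speed of $w_k$ is
$$\frac{4y_k|\theta_k|}{1-|\theta_k|^2}=2y_k\sinh d(0,\theta_k)\le y_2e^{M(x)} .\qedhere$$
\end{proof}

\section{Proof of the main theorem}\label{secPMT}

We first prove Theorem \ref{max}. By monotone convergence we may replace $f$ with $f_T$, that is, assume that $f$ has compact support. Let $0<\d_0\le c_0$, where $c_0\le1/16$ is a small absolute constant, and put
$$\d_n=2^{-n}\d_0,\qquad L_n=\log(1/\d_n),\qquad\eta_n=16\,\d_nL_n .$$
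We take $c_0$ so small that $\eta_n\le1/2$ for all $n\ge0$.

\medskip

{\bf The exceptional set.} Let $S\subset\R$ be the union of the following sets:
\begin{itemize}
\item the intervals $\{x:\ |x-\Re\zeta|\le\Im\zeta\}$ for $(\xi,\zeta)\in\mathcal F(\d_0)$;
\item for each $n\ge0$ and each $(\xi,\zeta)\in\mathcal F(\d_{n+1})$, the set of real parts of the bad points of Lemma \ref{lemTree}, applied at time $\xi$ with the parameters $\zeta$, $\d_n$, $\eta_n$.
\end{itemize}
Since $e^{-\eta_n/(4\d_n)}=\d_n^4$, Corollary \ref{corCover} and Lemma \ref{lemTree} show that the outer measure of $S$ is at most
\begin{equation}\label{eqS}
C\Big(\d_0^{-3}+\sum_{n\ge0}\d_n^4\,\d_{n+1}^{-3}\Big)\|f\|_2^2\le C\d_0^{-3}\|f\|_2^2 .
\end{equation}

Fix $x\notin S$ and $t\in\R$, and abbreviate
$$M=M(x),\qquad p(y)=\theta_-(t,x+iy),\qquad\alpha(y)=A^*(t,x+iy).$$
The function $\alpha$ is non-increasing. Moreover $\alpha\le\d_0$, since otherwise \eqref{eqNear} would place $x$ in one of the intervals of the first kind.

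\medskip

{\bf The contribution of one level.} We claim that if $0<y_1<y_2$ and $\d_{n+1}<\alpha(y_2)\le\alpha(y_1)\le\d_n$, then
\begin{equation}\label{eqLevel}
d(p(y_1),p(y_2))\le C\d_n(L_n+M).
\end{equation}
Put
$$y_*=\frac{\d_ne^{-M}}{7L_{n+1}}\,y_2 .$$
Since $\alpha(y_1)\le\d_n$, Lemma \ref{lemBloch} shows that the hyperbolic speed of $p(y)$ is at most $8\d_n/y$ for $y\ge y_1$. So the part of the curve $p$ between $\max(y_1,y_*)$ and $y_2$ has length at most
$$8\d_n\log(y_2/y_*)\le C\d_n(L_n+M).$$
It remains to estimate $d(p(y_1),p(y_*))$ when $y_1<y_*$.

Since $\alpha(y_2)>\d_{n+1}$, Corollary \ref{corCover} provides a pair $(\xi,\zeta)\in\mathcal F(\d_{n+1})$ with
$$\zeta\in V(x+iy_2),\qquad\Im\zeta\ge2y_2,\qquad|t-\xi|\le\frac{7L_{n+1}}{y_2}=\frac{\d_ne^{-M}}{y_*}.$$
Let $y$ be either $y_1$ or $y_*$. Then $|t-\xi|\le1/y$, and by the definition of $A^*$,
$$A(\xi,\cdot)\le\alpha(y)\le\d_n\quad\text{on }\G(x+iy).$$
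Also $\zeta\in V(x+iy)$ and $\Im\zeta\ge2y$. As $x\notin S$, the point $x+iy$ is not bad for $(\xi,\zeta)$, which means that
$$\rho\big(\theta_-(\xi,x+iy),\,\theta_-(\xi,\zeta)\big)\le\eta_n .$$
Using this for both values of $y$ we obtain
$$d\big(\theta_-(\xi,x+iy_1),\,\theta_-(\xi,x+iy_*)\big)\le6\eta_n .$$
Lemma \ref{lemTime} now takes us from time $\xi$ back to time $t$:
$$d(p(y_1),p(y_*))\le6\eta_n+2y_*e^M|t-\xi|\le6\eta_n+2\d_n .$$
This proves \eqref{eqLevel}.

\medskip

{\bf The maximal estimate.} The curve $p$ extends continuously to $[0,\infty]$, with $p(\infty)=0$ by \eqref{eqApriori}. Let
$$Y_n=\inf\{y>0:\ \alpha(y)\le\d_n\}\in[0,\infty].$$
Then $0=Y_0\le Y_1\le\dots$, and $\d_{n+1}<\alpha\le\d_n$ on $(Y_n,Y_{n+1})$. By \eqref{eqLevel} and continuity, the hyperbolic diameter of $p([Y_n,Y_{n+1}])$ is at most $C\d_n(L_n+M)$. For $y>\lim Y_n$ we have $\alpha(y)=0$, and there $p$ is constant by Lemma \ref{lemBloch}. In all cases $p(Y_n)\to0$. Therefore, for every $y\ge0$,
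$$d(0,p(y))\le C\sum_{n\ge0}\d_n(L_n+M)\le C_1\d_0(L_0+M)$$
with an absolute constant $C_1$. Taking the supremum over $y$ and $t$ gives
$$M\le C_1\d_0(L_0+M).$$
Recall that $M$ is finite. If $c_0$ is chosen so that $C_1c_0\le1/2$, it follows that $M\le2C_1\d_0L_0$. By \eqref{eqBdry},
$$\sup_{T>0}|\nlhat f_T(x)|\le\frac{M(x)}2\le C_1\d_0\log\frac1{\d_0}\le C\d_0^{3/4},\qquad x\notin S.$$
Given $0<\l<1$, take $\d_0=c\l^{4/3}$ with a small absolute constant $c$. Then the right side is at most $\l$, and \eqref{eqS} becomes $C\l^{-4}\|f\|_2^2$. Theorem \ref{max} is proved.

\medskip

{\bf Convergence.} Let now $f\in L^2(\R_+)$ be arbitrary and let $s\in\R$. By \eqref{eqMob}, the automorphism $\f^s_{0,T}$ sends the point $w_T=-\overline{\nlhat f_T(s)}$ to $0$. Hence for $R<T$,
$$\rho\big(\nlhat f_R(s),\nlhat f_T(s)\big)=\rho(w_R,w_T)=|\f^s_{0,T}(w_R)|=|\f^s_{R,T}(0)| .$$
By \eqref{eqBdry} the last quantity equals $|\nlhat g_T(s)|$, where $g=f-f_R$. Theorem \ref{max}, applied to $g$, gives
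$$\Big|\Big\{s:\ \sup_{T>R}\rho\big(\nlhat f_R(s),\nlhat f_T(s)\big)>\l\Big\}\Big|\le C\l^{-4}\int_R^\infty|f(t)|^2\,dt .$$
Letting $R\to\infty$, we see that for each $0<\l<1$ the set of those $s$ for which
$$\limsup_{T,T'\to\infty}\rho\big(\nlhat f_T(s),\nlhat f_{T'}(s)\big)>2\l$$
has measure zero. Since $(\D,\rho)$ is complete, $\nlhat f_T(s)$ converges to a point of $\D$ for almost every $s$.

The almost everywhere limit is also the limit in measure on bounded sets. The functions $\nlhat f_T$ are holomorphic in $\C_+$, continuous up to $\R$ and bounded by $1$, so they are the Poisson integrals of their boundary values. By dominated convergence they converge in $\C_+$ to the Poisson integral of the same limit. Thus the limit is $\nlhat f$ in either sense, and Theorem \ref{main} is proved. \qed

\section{Appendix}

\begin{lemma}
Let $s\in\R$ be such that $\nlhat f_T(s)\to\nlhat f(s)\in\D$, and let $K>0$. Then, as $T\to\infty$,
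$$a(T,z)=a(T,s)+o(1),\quad b(T,z)=b(T,s)+o(1),\quad\nlhat f_T(z)=\nlhat f(s)+o(1)$$
uniformly for complex $z$ with $|z-s|\le K/T$.
\end{lemma}

\begin{proof}
Let $\Sigma=\operatorname{diag}(1,-1)$ and $H(t)=\Phi(t,s)^{-1}\Sigma\,\Phi(t,s)$. Writing $\beta=\nlhat f_t(s)$, we compute from \eqref{eqPhi} that
$$H(t)=\frac1{1-|\beta|^2}\begin{pmatrix}1+|\beta|^2&2\bar\beta\\-2\beta&-1-|\beta|^2\end{pmatrix}.$$
So $H(t)$ is bounded and has a limit as $t\to\infty$. The matrix $U(t)=\Phi(t,s)^{-1}\Phi(t,z)$ solves
$$\dot U=i(z-s)H(t)U,\qquad U(0)=I.$$
Since $\frac1T\int_0^T\|H(t)-H(T)\|\,dt\to0$, Gronwall's inequality gives
$$U(T)=\exp\big(i(z-s)TH(T)\big)+o(1)$$
uniformly for $|z-s|\le K/T$.

The second row of $\Phi(T,s)$ is bounded as $T\to\infty$, and it is a left eigenvector of $H(T)$ with eigenvalue $-1$. Hence the second row of the identity $\Phi(T,z)=\Phi(T,s)U(T)$ reads
$$e^{-iTz}\big(b(T,z),\,a(T,z)\big)=e^{-iTz}\big(b(T,s),\,a(T,s)\big)+o(1).$$
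Since $|e^{iTz}|\le e^K$ and $|a(T,s)|\ge1$, all three relations follow.
\end{proof}

\end{document}
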